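\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsfonts,amsthm,hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\AAA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\bar{\mathbb Q}_\ell}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\HHH}{\mathrm H}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ee}{\mathfrak e}
\newcommand{\mm}{\mathfrak m}

\title{Exceptional monodromy of exponential sums in one variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

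\begin{abstract}
We show that each of the algebraic groups $F_4$, $E_6$, $E_7$ and $E_8$ is the monodromy group of an explicit family of one-variable exponential sums $t\mapsto\sum_x\chi(g(x))\psi(f(x)+tx)$. In particular, the exceptional case in \v Such's classification of Airy sheaves does occur: the curves $y^2+y=x^{57}+x^9+x^7+tx$ in characteristic $2$ have monodromy group $E_7$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite field of characteristic $p$, let $\ell\neq p$ be a prime, and let $\FF$ be a smooth $\Ql$-sheaf on $\AAA^1_k$ with geometric generic stalk $V$. Its geometric monodromy group $G\subseteq\GL(V)$ is the Zariski closure of the image of $\pi_1(\AAA^1_{\bar k})$. When $\FF$ is pure, Deligne's theorem \cite{Del80} expresses the statistics of the Frobenius traces of $\FF$ in terms of $G$. For the families of exponential sums met in practice, $G$ is nearly always finite or classical. Katz asked whether there are exponential sums governed by the other simple groups (see the introduction of \cite{HNY}).

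The most elementary families are the one-variable sums
\begin{equation}\label{sum}
S(t)=\sum_x\chi(g(x))\,\psi(f(x)+tx),
\end{equation}
where $f,g$ are rational functions, $\psi(x)=\exp(2\pi i\,\Tr(x)/p)$ and $\chi$ is a multiplicative character. The corresponding sheaf is the Fourier transform of a sheaf of rank one. Katz discovered that $\sum_x\chi_2(x)\psi(x^7+tx)$, with $\chi_2$ the quadratic character, has monodromy group $G_2$ for large $p$ \cite{Kat90,Kat04}. As far as we know, no other exceptional algebraic group has been obtained from a sum of the form \eqref{sum}.

When $g=1$ and $f$ is a polynomial one gets Airy sheaves. Their monodromy is classical for large $p$ \cite{Kat87}. For arbitrary $p$, \v Such \cite[Propositions 11.6, 11.7]{Such} showed that a Lie-irreducible Airy sheaf has classical monodromy, with one possible exception: $E_7$, for $p=2$ and rank $56$. Rojas-Le\'on \cite{RL} gave a criterion for the finiteness of the monodromy when $f=x^d$, and used it to show that the exception does not arise for monomials, because $x^{57}$ has finite monodromy. The finite groups attached to monomials were then determined by Katz and Tiep \cite{KT}. Laurent polynomials $f$ are studied in \cite{KTL,KRLT}, where the Weyl groups of types $E_6$ and $E_8$ appear.

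Local systems with the larger exceptional groups have come from other sources. Heinloth, Ng\^o and Yun \cite{HNY} obtained $F_4$, $E_7$ and $E_8$ from the geometric Langlands correspondence, with traces given by sums over subvarieties of large dimension of affine Grassmannians. The same method gives Airy sheaves for reductive groups \cite{JKY}, whose monodromy for large $p$ is studied in \cite{XY}. Kr\"amer, Litt and Maculan \cite{KLM} obtained $E_6$ from cubic threefolds.

We prove here that the four remaining exceptional groups already occur for the sums \eqref{sum}, each in its smallest non-trivial representation. The examples are the following (Theorems \ref{thmF4}, \ref{thmE8}, \ref{thmE6} and \ref{thmE7}). The subscript of each sheaf is its rank, and in the second line $\chi$ is any non-trivial character.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
\text{sheaf}&p&\chi(g(x))&f(x)&G\\ \hline
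\FF_{26}&3&\chi_2(x)&x^{25}+x^{17}+x^{13}+x^{11}-x^5+x^{-1}&F_4\\
\FF_{27}&2&\chi(x^8+x^2+x+x^{-2})&x^{17}+x^9&E_6\\
\FF_{56}&2&1&x^{57}+x^9+x^7&E_7\\
\FF_{248}&3&\chi_2(x)&x^{217}-x^{31}-x^{-31}&E_8
\end{array}
$$

The third line settles the case left open by \v Such. It gives a family of hyperelliptic curves of genus $28$ whose whole $\HHH^1$ has monodromy $E_7$. In characteristic $0$ the monodromy of a family of abelian varieties has only classical factors \cite{Del79}. That this restriction fails in characteristic $p$ was shown by B\"ultel \cite{Bul} with a deformation argument. The four sheaves are also rigid as $\GL_n$-local systems, so every exceptional type occurs for a rigid local system in the sense of \cite{Kat96}. We do not attempt to list all the sums \eqref{sum} with exceptional monodromy.

For $F_4$, $E_6$ and $E_8$, Section 2 reduces the problem to an identity between rational functions on the plane $x+y+z=0$, and Section 3 supplies the identities. This idea is taken from Katz's work on $G_2$, where the identity is $x^7+y^7+z^7=7xyz(xy+yz+zx)^2$. The group $E_7$ has no trilinear invariant and needs a different argument, given in Section 4. There we start from the finite monodromy group of $x^{57}$, which is contained in $E_7$, and enlarge its inertia group inside $E_7$ by Harbater's method of formal patching \cite{Har}.

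\section{A criterion for exceptional monodromy}

Let $\LL=\LL_{\chi(g)}\otimes\LL_{\psi(f)}$, and let $U\subseteq\AAA^1$ be the complement of the poles of $f$ and of the zeros and poles of $g$. In all our examples $\LL$ is ramified at every point of $\AAA^1\setminus U$, and $f$ has a pole of order $d\geq3$ prime to $p$ at infinity. Let $\FF$ be the Fourier transform of $\LL$. Its stalk at $t$ is $\HHH^1_c(U_{\bar k},\LL\otimes\LL_{\psi(tx)})$ and its trace function is $-S(t)$. We write $I\supset P$ for the inertia and wild inertia groups at $t=\infty$.

We recall some standard facts from \cite{Lau87} and \cite[Chapter 7]{Kat90}. The sheaf $\FF$ is smooth on $\AAA^1$, geometrically irreducible and pure of weight $1$, so the identity component $G^0$ is semisimple \cite{Del80}. As a representation of $I$, it is the direct sum of
\begin{itemize}
\item a summand of rank $d-1$ and slope $d/(d-1)$, and
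\item for each $a\in\AAA^1\setminus U$, the product of $\LL_{\psi(at)}$ with a representation of rank $s+1$ and slope $s/(s+1)$, where $s$ is the Swan conductor of $\LL$ at $a$. If $s=0$ and $g$ has order $m$ at $a$, this representation is $\LL_{\chi^{-m}}$.
\end{itemize}

Let $Z\subseteq G$ be the image of the ramification subgroup of $I$ of upper index $d/(d-1)$. It is an elementary abelian $p$-group, central in the image of $P$. In any representation of $G$, the fixed space of $Z$ is the part of slope $<d/(d-1)$. By the integrality of Swan conductors,
\begin{equation}\label{codim}
\text{the codimension of the fixed space of $Z$ is a multiple of $d-1$.}
\end{equation}
Write $d-1=mp^e$ with $p\nmid m$. Tame inertia acts on $Z$ by multiplication by the $m$-th roots of unity (see \cite[IV, \S2]{Ser}), so it permutes the non-trivial characters of $Z$ in orbits of length $m$. The summand of rank $d-1$ is irreducible under $I$, so it contains exactly $m$ characters of $Z$, each with multiplicity $p^e$. For the three sheaves considered in this section we get:
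$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|c}
\text{sheaf}&\text{slopes (multiplicities)}&\text{multiplicities of the characters of }Z\\ \hline
\FF_{26}&\frac{25}{24}\ (24),\ \ \frac12\ (2)&3\text{ and }2\\
\FF_{27}&\frac{17}{16}\ (16),\ \ 1\ (10),\ \ 0\ (1)&16\text{ and }11\\
\FF_{248}&\frac{217}{216}\ (216),\ \ \frac{31}{32}\ (32)&27\text{ and }32
\end{array}
$$
For $\FF_{27}$ we have used that $g=(x^{10}+x^4+x^3+1)/x^2$ has ten simple zeros. In the three cases the Swan conductor equals the rank, so the Euler characteristic of $\FF$ on $\AAA^1_{\bar k}$ is $0$.

We need the easy half of the integrality test used in \cite{RL}, in a form that does not involve the determinant.

\begin{lemma}\label{finite}
If $G$ is finite, then $|S(t)|^2/q$ is an algebraic integer for every finite extension $\F_q$ of $k$ and every $t\in\F_q$.
\end{lemma}

\begin{proof}
A Frobenius element normalizes the finite irreducible group $G$, so some power of it is a scalar. Its trace on $\End(V)$ is then a sum of roots of unity. By purity this trace is $|S(t)|^2/q$.
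\end{proof}

\begin{lemma}\label{primitive}
For $\FF_{26}$, $\FF_{27}$ and $\FF_{248}$, the representation $V$ of $G$ is primitive.
\end{lemma}

\begin{proof}
Otherwise $\FF=\pi_*\mathcal H$ geometrically, for a connected finite \'etale cover $\pi:C\to\AAA^1$ of degree $>1$. The degree divides the rank of $\FF$, so it is prime to $p$. A polynomial of such a degree has a critical point, so $C\not\cong\AAA^1$ and $C$ has Euler characteristic $\leq0$. Since $\mathcal H$ has Euler characteristic $0$, the Grothendieck--Ogg--Shafarevich formula shows that $C\cong\Gm$ and that $\mathcal H$ is tame. The two points at infinity of $C$ then give $\dim V^P\geq2$, which contradicts the table.
\end{proof}

\begin{proposition}\label{group}
Let $\FF$ be $\FF_{26}$, $\FF_{27}$ or $\FF_{248}$. Suppose that $G$ is infinite and fixes a non-zero vector of $V^{\otimes3}$. Then $G$ is $F_4$, $E_6$ or $E_8$ respectively.
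\end{proposition}

\begin{proof}
Let $N$ be minimal among the non-trivial closed connected normal subgroups of $G$. By Lemma \ref{primitive}, $V$ is isotypic under $N$. So $V=V_1\otimes V_2$, with $N$ irreducible on $V_1$ and trivial on $V_2$, and $G$ acts on both $\End(V_i)$. Suppose that $\dim V_2>1$, and let $V_i$ be the smaller factor. Its dimension is at most $2$, $3$ or $8$ respectively, so $\dim\End(V_i)<d-1$. By \eqref{codim}, $Z$ acts trivially on $\End(V_i)$. Then $\dim V_i$ divides the multiplicity in $V$ of every character of $Z$, which contradicts the table.

Hence $N$ is irreducible on $V$, and $G^0=N$. The group $G$ permutes the simple factors of $N$ transitively. If there are $r$ of them, $\dim V$ is an $r$-th power, so $r=1$ except perhaps for $27=3^3$. In that case $Z$ has order $2$, and by \eqref{codim} it does not move the three factors. Its generator is then a tensor product of three $3\times3$ matrices, and its $(-1)$-eigenspace in the $G$-module $\mathfrak{sl}_3^{\oplus3}$ has dimension at most $12$. By \eqref{codim} this eigenspace is zero, so $Z$ consists of scalars, which is false. Thus $G^0$ is simple and irreducible on $V$. As $Z$ is not scalar it acts non-trivially on $\mathrm{Lie}(G)$, and \eqref{codim} gives $\dim G\geq d-1$.

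Because of the invariant in $V^{\otimes3}$, every scalar in $G$ is a cube root of unity. We now use the lists of irreducible representations of small dimension (see for instance \cite{Lub}).

In dimension $26$, $G^0$ is one of $\SL_2$, $\SL_{26}$, $\mathrm{Sp}_{26}$, $\mathrm{SO}_{26}$, $F_4$. All but $F_4$ contain $-1$.

In dimension $248$ we have $\dim G\geq216$. For a classical group of this size, a non-trivial irreducible representation of dimension $\leq248$ is, up to duality, the standard one, a constituent of its exterior or symmetric square, or the adjoint one. Neither $248$ nor $249$ is a triangular number, and $249$ is not a square. So $G^0$ is one of $\SL_{248}$, $\mathrm{Sp}_{248}$, $\mathrm{SO}_{248}$, $E_8$. All but $E_8$ contain $-1$.

In these two cases $G$ is generated by $G^0$ and scalars. Since $f$ is odd, the substitution $x\mapsto-x$ shows that $\FF$ is geometrically self-dual. The scalars in $G$ are therefore trivial, and $G=G^0$.

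In dimension $27$, either $G^0$ is $\SL_{27}$ or $E_6$, or $V$ is self-dual under $G^0$ (types $A_1$, $A_2$, $G_2$, $B_3$, $C_4$, $B_{13}$). The group $\SL_{27}$ has too many scalars. If $V$ is self-dual under $G^0$, then $\FF^\vee\cong\FF\otimes\delta$ for a character $\delta$ of $\pi_1(\AAA^1_{\bar k})$, and every such character has $2$-power order. But $\FF|_I$ contains ten characters whose odd order part is $\LL_{\chi^{-1}}$, and $\FF^\vee|_I$ contains at most one, as $\chi\neq\chi^{-1}$. So $G^0=E_6$. Its normalizer in $\GL(V)$ is generated by $E_6$ and the scalars, and $E_6$ contains the cube roots of unity, so $G=E_6$.
\end{proof}

We write $u\equiv u'$ when $u-u'$ has the form $w^p-w$ in the field under consideration. Let $X\subset\AAA^3$ be the plane $x+y+z=0$.

\begin{lemma}\label{cubic}
Let $\chi$ have order $N>1$. Suppose that there is a non-constant $\varphi\in\bar k(X)$ such that
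\begin{equation}\label{identity}
f(x)+f(y)+f(z)\equiv\varphi\qquad\text{and}\qquad g(x)g(y)g(z)\in\varphi\cdot\bar k(X)^{\times N}.
\end{equation}
Then $G$ fixes a non-zero vector of $V^{\otimes3}$.
\end{lemma}

\begin{proof}
We may enlarge $k$ so that \eqref{identity} holds over $k$. Let $X_0=X\cap U^3$, and let $\mathcal M$ be the restriction of $\LL\boxtimes\LL\boxtimes\LL$ to $X_0$. All cohomology is taken over $\bar k$. By the K\"unneth formula and integration over $t$,
$$
\HHH^2_c(\AAA^1,\FF^{\otimes3})\cong\HHH^5_c\big(U^3\times\AAA^1,\LL^{\boxtimes3}\otimes\LL_{\psi(t(x+y+z))}\big)\cong\HHH^3_c(X_0,\mathcal M)(-1).
$$
As $G$ is reductive, it is enough to show that this group is non-zero.

On a dense open set $X_1\subseteq X_0$, the function $\varphi$ is a dominant map to $\Gm$ and $\mathcal M\cong\varphi^*\mathcal N$, where $\mathcal N=\LL_\chi\otimes\LL_\psi$. The group $\HHH^1(\Gm,\mathcal N^\vee)$ has dimension $1$ and weight $1$, since Frobenius acts on it by a Gauss sum. It injects into $\HHH^1(X_1,\mathcal M^\vee)$, because the image of $\pi_1(X_1)$ has finite index in $\pi_1(\Gm)$. By Poincar\'e duality the weight $3$ occurs in $\HHH^3_c(X_1,\mathcal M)$. In the exact sequence
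$$
\HHH^2_c(X_0\setminus X_1,\mathcal M)\to\HHH^3_c(X_1,\mathcal M)\to\HHH^3_c(X_0,\mathcal M)
$$
the first term has weights $\leq2$. So the last term is non-zero.
\end{proof}

Lemma \ref{finite}, Proposition \ref{group} and Lemma \ref{cubic} together give the criterion.

\begin{thm}\label{criterion}
Let $\FF$ be $\FF_{26}$, $\FF_{27}$ or $\FF_{248}$. Suppose that \eqref{identity} has a non-constant solution, and that $G$ is infinite, which is the case if some $|S(t)|^2/q$ is not an algebraic integer. Then $G$ is $F_4$, $E_6$ or $E_8$ respectively.
\end{thm}

\section{Explicit identities}

We begin with $p=3$.

\begin{lemma}\label{inf3}
The sheaves $\FF_{26}$ and $\FF_{248}$ have infinite geometric monodromy.
\end{lemma}

\begin{proof}
Take $q=81$ and put $e(x)=\Tr(f(x)+tx)\in\F_3$. Since $e$ is odd and $\chi_2(-1)=1$, pairing $x$ with $-x$ gives $S(t)=-\frac32n(t)$, where $n(t)$ is the sum of $\chi_2(x)$ over the $x\neq0$ with $e(x)\neq0$. The reduction of $n(t)$ modulo $3$ is
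$$
\sum_{x\neq0}x^{40}e(x)^2=n(0)+\Tr(\kappa t),
$$
where $\kappa$ is the coefficient of $x^{39}$ in $\Tr f(x)$ modulo $x^{80}-1$. There are no terms quadratic in $t$, because $40$ is not a sum of two of the numbers $1,3,9,27$. The orbit of $39$ modulo $80$ under multiplication by $3$ is $\{13,39,37,31\}$, so $\kappa=1$ for $\FF_{26}$ and $\kappa=-1$ for $\FF_{248}$. Hence $3\nmid n(t)$ for some $t$, and then $|S(t)|^2/81$ is not integral.
\end{proof}

On $X$ put $v=y-x$, $b=xyz$ and $B=b/v^3$. Then $y=x+v$ and $z=x-v$, so $x/v$, $y/v$, $z/v$ are the roots of $Y^3-Y-B$. Thus $x^n+y^n+z^n=v^np_n$, where the power sums $p_n=\sum Y^n$ satisfy
$$
p_0=p_1=0,\qquad p_2=-1,\qquad p_n=p_{n-2}+Bp_{n-3}.
$$

\begin{thm}\label{thmF4}
In characteristic $3$, the geometric monodromy group of the sums
$$
\sum_{x\neq0}\chi_2(x)\,\psi(x^{25}+x^{17}+x^{13}+x^{11}-x^5+x^{-1}+tx)
$$
is $F_4$, in its representation of dimension $26$.
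\end{thm}

\begin{proof}
The recurrence gives
\begin{gather*}
p_{25}=B^7+B,\qquad p_{17}=-B^5+B^3-B,\qquad p_{13}=-B^3+B,\\
p_{11}=-B^3-B,\qquad p_5=-B,\qquad p_{-1}=-1/B.
\end{gather*}
With $w=v^2$, the function $\Phi=f(x)+f(y)+f(z)$ is therefore
$$
\Phi=w^2b^7-wb^5+(w^4-w^2-w)b^3+(w^{11}-w^7+w^5-w^4+w)b-w/b.
$$
Let $m=b^2+w^3-w-1+w^{-1}$. Then
\begin{align*}
m^2&=b^4-(w^3-w-1+w^{-1})b^2+w^6+w^4+w^3-w-1+w^{-1}+w^{-2},\\
m^3&=b^6+w^9-w^3-1+w^{-3},
\end{align*}
and comparing coefficients we find $\Phi+b^3-b=-w/b+w^2bm^3-wbm^2$. Replacing the last term by its cube,
$$
\Phi\equiv-\frac wb\,(1+wb^2m^3)^2.
$$
The right hand side is $xyz$ times a square in $\bar k(X)$, so it solves \eqref{identity}. We conclude by Lemma \ref{inf3} and Theorem \ref{criterion}.
\end{proof}

\begin{thm}\label{thmE8}
In characteristic $3$, the geometric monodromy group of the sums
$$
\sum_{x\neq0}\chi_2(x)\,\psi(x^{217}-x^{31}-x^{-31}+tx)
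$$
is $E_8$, in its adjoint representation.
\end{thm}

\begin{proof}
Put $D=B^2+1$ and $u=B^8+B^2+1$, so that $D^4=u+B^6$. A root $Y$ of $Y^3-Y-B$ satisfies
$$
Y^3=Y+B,\quad Y^{27}=Y+Bu,\quad Y^{81}=Y+Bu+B^{27},\quad Y^{-1}=(Y^2-1)/B.
$$
We have $31=1+3+27$ and $217=1+2\cdot27+2\cdot81$, and the values of $p_0,\ldots,p_6$ are $0,0,-1,0,-1,-B,-1$. It follows that
\begin{align*}
p_{217}&=\textstyle\sum Y(Y+Bu)^2(Y+Bu+B^{27})^2=BuD^{27},\\
p_{31}&=\textstyle\sum Y(Y+B)(Y+Bu)=-B(u+1),\\
B^{31}p_{-31}&=\textstyle\sum(Y^2-1)\big((Y+B)^2-1\big)\big((Y+Bu)^2-1\big)\\
&=B^2(u+1)-(B^2-1)(B^2u^2-1)=B^{18}D^2-u^2D^3.
\end{align*}
With $s=v^{31}$, the function $\Phi=f(x)+f(y)+f(z)$ is therefore
$$
\Phi=BuD^{27}s^7+B(u+1)s+\frac{u^2D^3-B^{18}D^2}{B^{31}s}.
$$
Let $T=B^8s^2$ and
$$
\varphi=\frac{-(D^{18}T^3+uD^9T^2+u^2T+D^3)^2}{(B^{13}s)^3}.
$$
Since $D^{12}-u^3=B^{18}$, the numerator equals
$$
uD^{27}T^5+uB^{18}T^2+u^2D^3T-\big(D^{12}T^2-(D^7+uD^3)T+D^2\big)^3.
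$$
The last term contributes a cube to $\varphi$. Replacing it by its cube root, we get
$$
\varphi\equiv BuD^{27}s^7-B^3D^{12}s^3+\frac{u+uD^3+D^7}{B^5}\,s+\frac{u^2D^3-B^{18}D^2}{B^{31}s}.
$$
Now $B^3D^{12}s^3\equiv BD^4s$, and from $D^3=B^6+1$ we obtain
$$
u+uD^3+D^7-B^6D^4=u+u(B^6+1)+D^4=B^6(u+1).
$$
So $\varphi\equiv\Phi$. Modulo squares in $\bar k(X)$ we have $\varphi=Bv=xyz$, so $\varphi$ solves \eqref{identity}. We conclude by Lemma \ref{inf3} and Theorem \ref{criterion}.
\end{proof}

From now on $p=2$. To treat $\FF_{27}$ and $\FF_{56}$ we need to know their local monodromy more precisely. In the following discussion and in Lemma \ref{phase}, $\bar k$ may be any algebraically closed field of characteristic $2$.

Let $Q(x)=\sum_{i=1}^na_ix^{2^i+1}$ with $a_i\in\F_2$ and $a_n=1$, and let $\cA_Q$ be the Fourier transform of $\LL_{\psi(Q)}$. It is a symplectic sheaf of rank $2^n$ (compare \cite{GV}). We write $\cA_Q(a)$ for its pull-back by a function $a$. Since $\cA_Q$ is defined over $\F_2$, we have $\cA_Q(a^2)\cong\cA_Q(a)$. Put $Q^*(z)=\sum a_i(z^{2^i}+z^{2^{-i}})$. For $a$ and $z$ in a perfect field we have $Q(x+z)\equiv Q(x)+Q^*(z)x+Q(z)$, and so
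\begin{equation}\label{shift}
\cA_Q(a)\cong\cA_Q(a+Q^*(z))\otimes\LL_{\psi(Q(z)+az)}.
\end{equation}
The same formula, applied in the coordinates $(x,x+z)$ on $\AAA^2$, gives geometrically
\begin{equation}\label{square}
\cA_Q\otimes\cA_Q\cong\bigoplus_{Q^*(z)=0}\LL_{\psi(zt)}.
\end{equation}
In particular the geometric monodromy group of $\cA_Q$ is a finite $2$-group. For $Q=x^3$ it is the quaternion group $Q_8\subset\SL_2$, and $z$ runs over $\F_4$ in \eqref{square}.

Let $K$ be the perfection of the maximal tame extension of $\bar k((1/t))$. It is a valued field with absolute Galois group $P$.

\begin{lemma}\label{phase}
Let $\eta$ be an affine coordinate on the $x$-line over $K$, and let $a,a'\in K$ with $|a|>1$. Let $\Delta$ be the disc $|\eta-\eta_0|\leq1$, where $\eta_0\in\bar K$ satisfies $Q^*(\eta_0)=a$. Suppose that
$$
f(x)+tx\equiv Q(\eta)+a\eta+a'+e,\qquad g(x)=g_0(1+e')
$$
in $K(\eta)$, with $g_0\in K^\times$ and $|e|,|e'|<1$ on $\Delta$. Then $\cA_Q(a)\otimes\LL_{\psi(a')}$ is a subrepresentation of $\FF|_P$.
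\end{lemma}

\begin{proof}
Two choices of $\eta_0$ differ by an element of $\bar k$, so $\Delta$ is stable under $P$. Let $N$ be the order of $\chi$, and let $C$ and $C'$ be the smooth projective curves over $K$ given by
$$
C:\ y^2+y=f(x)+tx,\ \ w^N=g(x),\qquad\qquad C':\ y^2+y=Q(\eta)+a\eta+a'.
$$
The element $g_0$ is an $N$-th power in $K$. On $\Delta$, the usual power series give a solution of $y^2+y=e$ and an $N$-th root of $1+e'$, both fixed by $P$. So the preimage of $\Delta$ in $C$ is $P$-equivariantly isomorphic to its preimage in $C'\times\mu_N$.

Over $\bar K$, the curve $C'$ is isomorphic to $y^2+y=Q(\eta-\eta_0)$. It thus has good reduction $\bar C'$, of positive genus, and the preimage of $\Delta$ reduces to the affine part of $\bar C'$. Hence $\bar C'\times\mu_N$ is the normalization of a union of components of a semistable reduction of $C$. It follows that $\HHH^1(C'_{\bar K}\times\mu_N)$ is a subquotient of $\HHH^1(C_{\bar K})$, compatibly with the action of $P\times\F_2\times\mu_N$. Take the $(\psi,\chi)$-components, and recall that $P$ acts semisimply.
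\end{proof}

\begin{thm}\label{thmE6}
In characteristic $2$, for every non-trivial multiplicative character $\chi$, the geometric monodromy group of the sums
$$
\sum_{x\neq0}\chi(x^8+x^2+x+x^{-2})\,\psi(x^{17}+x^9+tx)
$$
is the simply connected group $E_6$, in a representation of dimension $27$.
\end{thm}

\begin{proof}
We first show that $\varphi=g(x)g(y)g(z)$ solves \eqref{identity}. Write $g(x)=\lambda(x)+x^{-2}$ with $\lambda(x)=x^8+x^2+x$. On $X$, the functions $x,y,z$ are the roots of a cubic $Y^3+aY+b$, and for such a root
$$
Y^2\lambda(Y)=(a^4+ab^2+a)Y^2+(b^3+b+a)Y+a^2b^2+b.
$$
The first two elementary symmetric functions of the three values of $c_2Y^2+c_1Y+c_0$ are $c_0$ and $c_2^2a^2+c_1^2a+c_1c_2b+c_0^2$. For $Y^2\lambda(Y)$ they are therefore
$$
e_1=a^2b^2+b,\qquad e_2=a^{10}+a^5b+a^4b^4+a^4b^2+a^4+a^3+a^2b^3+a^2b+b^2.
$$
Thus
\begin{align*}
\varphi-\lambda(x)\lambda(y)\lambda(z)=\frac{e_2+e_1+1}{b^2}&=\theta^2+\theta+\frac{a^3+b^2}{b^2},\\
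\text{where}\quad\theta&=\frac{a^5+a^2+1}{b}+a^2b+a^2.
\end{align*}
Also $(a^3+b^2)/b^2=\theta_1^2+\theta_1$ for $\theta_1=(x^2y+y^2z+z^2x)/b$. Since $\lambda$ is additive, $\lambda(x)+\lambda(y)+\lambda(z)=0$, so
$$
\varphi\equiv\lambda(x)\lambda(y)\lambda(z)=\lambda(x)^3+\lambda(y)^3+\lambda(z)^3.
$$
Finally,
$$
\lambda(x)^3=x^{24}+x^{18}+x^{17}+x^{12}+x^{10}+x^6+x^5+x^4+x^3\equiv x^{17}+x^9+x,
$$
and hence $\varphi\equiv f(x)+f(y)+f(z)$.

By Theorem \ref{criterion} it remains to see that $G$ is infinite. Apply Lemma \ref{phase} with $Q=f$, $\eta=x$, $a=t$, $a'=0$ and $g_0=t^{1/2}$. It shows that the summand of rank $16$ of $\FF|_I$ agrees with $\cA_f$ on $P$. Both are irreducible under $I$, so this summand is $\cA_f\otimes\nu$ for a tame character $\nu$. The determinants of $\FF$ and $\cA_f$ have $2$-power order, so $\nu^{16}\LL_\chi^{-10}\LL_\chi^2=1$, that is, $\nu^2=\LL_\chi$. Let $N$ be the order of $\chi$. Taking elements of odd order in the image of $I$, we see that for every $\zeta\in\mu_N$ the group $G$ contains an element whose eigenvalues are $\zeta$, $\zeta\cdot\zeta^{-3}$ and $\zeta\cdot\zeta^3$.

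By a theorem of Blichfeldt \cite{Bli}, if all eigenvalues of an element of a finite primitive linear group lie within an angle $\pi/3$ of one of them, then the element is a scalar. With Lemma \ref{primitive}, this shows that $G$ is infinite when $N/\gcd(N,3)\geq7$. For the remaining orders $3,5,9,15$ we use Lemma \ref{finite}.

For $N=3,5,15$ take $t=1$ in $\F_{16}=\F_2(\gamma)$, where $\gamma^4=\gamma+1$. The set $U(\F_{16})$ consists of the conjugates of $\gamma,\gamma^3,\gamma^7$. At these three points $g$ takes the values $\gamma^{11},\gamma^2,\gamma^{11}$, and $\psi(f(x)+x)=-1$. So $S(1)=-(\tau+2\bar\tau)$, where $\tau=\sum_{i=0}^3\chi(\gamma)^{2^i}$ is $-2$, $-1$ or $(1\pm\sqrt{-15})/2$. Then $|S(1)|^2$ is $36$, $9$ or $6$, which is not divisible by $16$.

For $N=9$ take $t=0$ in $\F_{64}=\F_2(\gamma)$, where $\gamma^6=\gamma+1$. The six points of $\F_8\setminus\F_2$ contribute $6$ to $S(0)$. The other points of $U(\F_{64})$ are the conjugates of the following $\gamma^j$:
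$$
\begin{array}{c|ccccccccc}
j&1&3&5&7&11&13&15&23&31\\ \hline
\log_\gamma g(\gamma^j)&21&34&52&54&23&20&43&1&21\\
\text{contribution of the orbit}&3&0&0&6&0&0&0&0&3
\end{array}
$$
So $S(0)=18$, and $18^2$ is not divisible by $64$.
\end{proof}

\begin{rmk}
The functions $f$ and $g$ were found by constructing a homomorphism from $I$ to the exceptional group, with the Swan conductors that rigidity requires, and computing its inverse local Fourier transform. The homomorphisms take values in the normalizer of a maximal torus of $F_4$, in a Levi subgroup of type $D_5$ of $E_6$, and in the normalizer of a subgroup of type $A_2^4$ of $E_8$. The proofs above do not depend on this.
\end{rmk}

\section{The monodromy in the Airy case}

We keep $p=2$. For $c\in\bar k$, let $\GG_c$ be the Fourier transform of $\LL_{\psi(f_c)}$, where
$$
f_c(x)=x^{57}+c^4x^9+cx^7.
$$
These are the fibers of a smooth sheaf of rank $56$ on the $(t,c)$-plane, and $\GG_1=\FF_{56}$. Each $\GG_c$ is self-dual and has the single slope $57/56$ at infinity.

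In this section $E$ is the simply connected group of type $E_7$ over $\Ql$, $\ee$ is its Lie algebra and $V$ is its faithful representation of dimension $56$. Call the translates of $\{1,2,4\}$ in $\ZZ/7$ \emph{lines}. They form a Fano plane. Up to conjugacy, $E$ has a unique subgroup $M$ of type $A_1^7$. It is a quotient of $\prod_{i\in\ZZ/7}\SL(V_i)$ with $\dim V_i=2$, and
$$
V=\bigoplus_{L}\bigotimes_{i\in L}V_i,\qquad\ee=\mm\oplus\bigoplus_L\bigotimes_{i\notin L}V_i,
$$
where $L$ runs over the lines and $\mm=\mathrm{Lie}(M)$. The centralizer of $M$ is its center $Z(M)\cong(\ZZ/2)^4$, and $N_E(M)/M$ is the group of all permutations of $\ZZ/7$ that preserve the lines.

We first construct a family of local monodromies with values in $N_E(M)$. Let $\alpha\in\F_8$ satisfy $\alpha^3=\alpha+1$, let $\omega\in\F_4$ be a primitive cube root of unity, and put $\cA=\cA_{x^3}$. The seven sheaves $\cA(T_i)$ on $\AAA^7$ define a homomorphism $\vartheta:\pi_1(\AAA^7,0)\to Q_8^7\to M$. Let $\tau$ be the automorphism $(T_i)\mapsto(\omega T_{i+1})$ of $\AAA^7$, which has order $21$. Since $\cA(\omega T)\cong\cA(T)$ and translation preserves the lines, there is $\nu\in N_E(M)$ with $\vartheta\circ\tau_*=\nu\vartheta\nu^{-1}$. The element $\nu^{21}$ lies in $M$ and centralizes the image of $Q_8^7$, so it lies in $Z(M)$. After replacing $\nu$ by $\nu^{22}$ we have $\nu^{21}=1$. Let $\Gamma$ be the finite group generated by $\nu$ and the image of $\vartheta$. We have obtained a $\tau$-equivariant $\Gamma$-torsor on $\AAA^7$.

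Let $b$ be a parameter and $h(r)=r^{19}+br$. Since $h(\omega r)=\omega h(r)$, the map
$$
r\mapsto\big(h(\alpha^ir)\big)_{i\in\ZZ/7}
$$
intertwines $r\mapsto\alpha\omega r$ with $\tau$. The pull-back of our torsor therefore descends to a $\Gamma$-torsor $\mathcal T$ on $\Gm\times\AAA^1$, with coordinates $t=r^{21}$ and $b$. Let $\rho_b:I\to\Gamma$ be its local monodromy at $t=\infty$. On $P$, the $i$-th component of $\rho_b$ is $\cA(h(\alpha^ir))$.

\begin{proposition}\label{local}
Over any algebraically closed field of characteristic $2$, and for $b=c^4$, we have $V\circ\rho_b\cong\GG_c|_I$.
\end{proposition}

\begin{proof}
Let $W$ be the representation $\bigotimes_{i\in\{1,2,4\}}\cA(h(\alpha^ir))$ of $P$. By the K\"unneth formula it is the cohomology of $\AAA^3$ with coefficients in the Artin--Schreier sheaf of $\sum_i(x_i^3+h(\alpha^ir)x_i)$. Substitute $x_i=\alpha^{5i}y_0+\alpha^{3i}y_1+\alpha^{6i}y_2$. This is invertible because $\alpha^5,\alpha^3,\alpha^6$ is a basis of $\F_8$. The sum $\sum_{i\in\{1,2,4\}}\alpha^{ni}$ is $0$ for $n=1,2,4$ modulo $7$ and is $1$ otherwise, so the function becomes
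$$
y_0^2y_1+y_1^2y_2+y_2^2y_0+(r^{19}+br)y_0+bry_2.
$$
As $y_0^2y_1+y_1^2y_2\equiv y_1^2(y_0^4+y_2)$, integration over $y_1$ imposes $y_2=y_0^4$. Hence
\begin{equation}\label{W}
W\cong\cA_{x^9}\big(r^{19}+br+(br)^{1/4}\big).
\end{equation}

On the other hand, let $s=r^{1/8}\in K$, so that $t=s^{168}$. Put $x=s^3(1+\epsilon)$ and $\epsilon=s^{-19}\eta$. Then
$$
f_c(x)+tx=s^{171}(1+\epsilon)\sum_{j=1}^7\epsilon^{8j}+c^4s^{27}(1+\epsilon)(1+\epsilon^8)+cs^{21}(1+\epsilon)^7.
$$
Replace each $s^{171}\epsilon^{8j}$ by the equivalent term $s^{171/8}\epsilon^j$. On the disc $|\eta|\leq|s|$ we have $|\epsilon|\leq|s|^{-18}$, and we get
$$
f_c(x)+tx\equiv\eta^9+a\eta+a'+e,\qquad a=s^{19/8}+c^4s^8+cs^2,\quad a'=c^4s^{27}+cs^{21},
$$
with $|e|<1$ on that disc. It contains the disc $\Delta$ of Lemma \ref{phase}, because $|\eta_0|=|a|^{1/8}\leq|s|$. So $\cA_{x^9}(a)\otimes\LL_{\psi(a')}$ occurs in $\GG_c|_P$. Now apply \eqref{shift} with $z=(c^4s^8+cs^2)^{1/8}$. We have $z^9+az=s^{19/8}z=(a')^{1/8}$, and therefore
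$$
\cA_{x^9}(a)\otimes\LL_{\psi(a')}\cong\cA_{x^9}(s^{19/8}+z^{1/8}).
$$
The $64$-th power of $s^{19/8}+z^{1/8}$ is $r^{19}+c^4r+cr^{1/4}$. By \eqref{W}, $W$ occurs in $\GG_c|_P$.

The restriction of $V\circ\rho_b$ to $P$ is a sum of seven $I$-conjugates of $W$. So all its slopes are $57/56$, and it is irreducible under $I$. Two irreducible representations of $I$ with a common constituent on $P$ differ by a tame character: $V\circ\rho_b\cong\GG_c|_I\otimes\delta$. Both representations are self-dual, so $\GG_c|_I\otimes\delta^2\cong\GG_c|_I$. Then $\delta$ has finite order, which is odd, and so $\GG_c|_I\otimes\delta\cong\GG_c|_I$.
\end{proof}

Let $Z\subseteq\rho_b(I)$ be the ramification group of index $57/56$, as in Section 2.

\begin{lemma}\label{Z}
The seven summands $\bigotimes_{i\in L}V_i$ of $V$ are irreducible and pairwise non-isomorphic under $P$. The group $Z$ has order $8$, does not depend on $b$, and satisfies $Z(M)=Z\times\{\pm1\}$. Under $\rho_b$, the module $\mm$ is irreducible of slope $19/21$, and $\ee/\mm$ has the single slope $57/56$.
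\end{lemma}

\begin{proof}
The constituents of $V$ under $P$ are distinct and are permuted transitively by tame inertia. Their number is odd and their dimension is a power of $2$. So there are seven of dimension $8$, and they are the given summands. Being central in $\rho_b(P)$, the group $Z$ acts on them by characters, and hence $Z\subseteq Z(M)$. By Section 2 these seven characters are distinct, and $\nu$ permutes the non-trivial characters of $Z$ in orbits of length $7$. So $Z=[\nu,Z(M)]$, which has order $8$ and does not contain $-1$.

The complement of a line is the symmetric difference of two other lines, so $Z$ has no fixed vector in $\ee/\mm$. By \eqref{square}, $P$ acts on $\mm$ by the characters $\LL_{\psi(uh(\alpha^ir))}$ with $u\in\F_4^\times$. These have slope $19/21$, which forces $\mm$ to be irreducible under $I$.
\end{proof}

\begin{lemma}\label{seed}
There is a homomorphism $\sigma_0:\pi_1(\AAA^1_{\bar\F_2})\to E$ with finite image whose restriction to $I$ is $\rho_0$.
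\end{lemma}

\begin{proof}
We have $57=(8^3+1)/(8+1)$, and the geometric monodromy group of $\GG_0$ is $\mathrm{PSU}_3(8)$ in its Weil representation of dimension $56$ \cite[\S10.2]{KT}. By Griess and Ryba \cite{GR}, $\mathrm{PSU}_3(8)$ embeds in $E$ (the isogeny type is irrelevant, as the Schur multiplier has order $3$). This group has only one non-trivial irreducible representation of dimension $\leq56$. So there is a homomorphism $\sigma_0$ to $E$, with finite image, such that $V\circ\sigma_0\cong\GG_0$. We are free to conjugate $\sigma_0$. We are also free to pull it back by $t\mapsto\omega t$, since this preserves $\GG_0$. Put $\sigma=\sigma_0|_I$. By Proposition \ref{local}, $\sigma$ and $\rho_0$ have the same kernel, and we also regard $\sigma$ as a homomorphism on $\rho_0(I)$.

\emph{Step 1: the fixed space $\mm'$ of $\sigma(Z)$ in $\ee$.} A non-central involution of $E$ has centralizer of type $A_1D_6$ and trace $5$ on $\ee$. So $\dim\mm'=(133+7\cdot5)/8=21$. The group $P$ acts on $\mm'$ through $\rho_0(P)/(\rho_0(P)\cap Z(M))$, whose characters are the $\LL_{\psi(ur^{19})}$ with $u\in\F_{64}$. It does not act trivially. Otherwise the sheaf $\ee\circ\sigma_0$ would have Swan conductor $114<133$, hence a non-zero invariant, against the irreducibility of $\GG_0$. So the characters in $\mm'$ are given by the $u$ in one coset of $\mu_{21}$ in $\F_{64}^\times$. Multiplying $r$ by a $63$-rd root of unity multiplies $t$ by a power of $\omega$, and permutes these cosets transitively. We may thus assume that the coset is $\mu_{21}$. Then $\mm'$ is isomorphic to $\mm\circ\rho_0$, both being induced from the same character of $\rho_0(P)$.

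\emph{Step 2: reduction to $\mm'=\mm$.} The reductive Lie algebra $\mm'$ has rank $\leq7$ and is irreducible under $I$. So it is semisimple with isomorphic simple factors, of type $A_1^7$, $B_3$ or $C_3$. An element of order $21$ of $\rho_0(I)$ has a fixed space of dimension $1$ in $\mm'$, which is impossible for an automorphism of $B_3$ or $C_3$. After conjugation we may therefore assume that $\mm'=\mm$, and then $\sigma(I)\subseteq N_E(M)$.

\emph{Step 3: the action on $\mm$.} Let $I_7$ be the unique subgroup of index $7$ in $I$. Under $\rho_0$ it acts on the seven factors of $\mm$ by pairwise non-isomorphic irreducible representations $R_i$, each with image the alternating group of degree $4$. Under $\sigma$ it also preserves the factors, and we renumber them so that it acts on the $i$-th one by $R_i$. In the new numbering the set of lines is still invariant under translation, so it consists of the translates of $\{1,2,4\}$ or of those of $\{3,5,6\}$. The representation $R_i|_P$ contains $\LL_{\psi(\alpha^{5i}r^{19})}$, and $\alpha^{15}+\alpha^{25}+\alpha^{30}=0$. So $R_3\otimes R_5\otimes R_6$ has a non-zero $P$-invariant. If $\{3,5,6\}$ were a line, the corresponding summand of $V$ would be reducible under $P$, against Lemma \ref{Z}. The renumbering thus preserves the lines, and is induced by an element of $N_E(M)$.

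After conjugating by $N_E(M)$ we may now assume that $\sigma$ and $\rho_0$ define the same action of $I_7$ on $\mm$. This action has trivial centralizer in $\mathrm{Aut}(\mm)$, and $I_7$ is normal in $I$. So they define the same action of $I$ on $\mm$.

\emph{Step 4: the center.} We now have $\sigma=z\rho_0$ for a cocycle $z$ of $\rho_0(I)$ with values in $Z(M)$. On $\rho_0(I_7)\subseteq M$ this cocycle is a homomorphism. For $b=0$ the construction of $\mathcal T$ involves only $r^{19}$, so $\rho_0$ is the pull-back by $t\mapsto t^{19}$ of a homomorphism with the same image. A character of order $2$ of $\rho_0(I_7)$ would therefore have, on $I_7$, a Swan conductor that is a positive multiple of $19$. This is impossible, as the largest slope on $I_7$ is $57/8$. So $z$ factors through $I/I_7$, which has odd order. It is then a coboundary, and $\sigma$ is conjugate to $\rho_0$.
\end{proof}

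\begin{proposition}\label{patch}
Let $\Omega$ be an algebraic closure of $\bar\F_2((b))$, and let $c=b^{1/4}\in\Omega$. There is a continuous homomorphism $\sigma:\pi_1(\AAA^1_\Omega)\to E$, with local monodromy $\rho_b$ at infinity, such that $V\circ\sigma\cong\GG_c$.
\end{proposition}

\begin{proof}
The group $\Gamma$ and the image of $\sigma_0$ are finite subgroups of $E(k_\lambda)$, for some finite extension $k_\lambda$ of $\mathbb Q_\ell$. Both contain $\rho_0(I)$. Since $\ell$ is odd, Lemma \ref{Z} shows that $V\circ\rho_0$ remains irreducible modulo $\lambda$, so it has a unique stable lattice $\Lambda$ up to homothety. Both finite groups therefore lie in the profinite group $\Pi=E(k_\lambda)\cap\GL(\Lambda)$.

Let $\Pi'$ be a finite quotient of $\Pi$, put $R=\bar\F_2[[b]]$, and consider the rings
$$
R_1=\bar\F_2[t][[b]],\qquad R_2=\bar\F_2[[t^{-1},b]],\qquad R_0=\bar\F_2((t^{-1}))[[b]].
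$$
Harbater's patching theorem \cite[Theorem 1]{Har} says that giving a finite flat scheme with $\Pi'$-action over $\mathbb P^1_R$ is equivalent to giving such schemes over $R_1$ and $R_2$, together with an isomorphism over $R_0$. Over $R_1$ we take the $\Pi'$-torsor defined by $\sigma_0$. Over $R_2$ we take the normalization of $R_2$ in the $\Pi'$-torsor over $R_2[t]$ induced from $\mathcal T$. It is flat, being normal of dimension $2$ and finite over a regular ring. Over $R_0$ both schemes are \'etale, and by Lemma \ref{seed} they are identified modulo $b$. This identification lifts uniquely to $R_0$.

The patched scheme is a $\Pi'$-torsor over $\AAA^1_R$, because this can be checked on the flat cover of $\mathbb P^1_R$ by the two patches. The construction is compatible with change of $\Pi'$. In the limit we obtain $\sigma:\pi_1(\AAA^1_\Omega)\to\Pi$, and the inclusion $R_2[t]\subset\Omega((t^{-1}))$ shows that its local monodromy is $\rho_b$.

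By Proposition \ref{local}, the sheaf $V\circ\sigma$ has the same local monodromy as $\GG_c$. By \cite{Lau87} its Fourier transform is then smooth of rank $1$ on $\AAA^1_\Omega$, with the same local monodromy at infinity as $\LL_{\psi(f_c)}$. The ratio of these two characters is unramified on $\mathbb P^1_\Omega$, so it is trivial. By Fourier inversion, $V\circ\sigma\cong\GG_c$.
\end{proof}

\begin{thm}\label{thmE7}
In characteristic $2$, for every $c\in\bar\F_2^\times$, the geometric monodromy group of the sums
$$
\sum_x\psi(x^{57}+c^4x^9+cx^7+tx)
$$
is the simply connected group $E_7$, in its representation of dimension $56$.
\end{thm}

\begin{proof}
Let $G_c$ be the group in question, and let $G_\Omega$ be the geometric monodromy group for the transcendental value $c=b^{1/4}\in\Omega$. By Proposition \ref{patch}, $G_\Omega\subseteq E$. By the specialization theorem \cite[Theorem 8.18.2]{Kat90}, every $G_c$ is conjugate in $\GL(V)$ to a subgroup of $G_\Omega$.

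The reductive group $G_\Omega$ is irreducible on $\ee$. Indeed, by Lemma \ref{Z} some irreducible summand of $\ee$ contains $\mm$. If its dimension is $21+n$, its Swan conductor is $19+57n/56$. Its Euler characteristic $2-n/56$ on $\AAA^1_\Omega$ is $\leq0$, since it has no coinvariants. So $n=112$. It follows that $\mathrm{Lie}(G_\Omega)$ is $0$ or $\ee$.

For $x\in\F_8^\times$ we have $\Tr(f_1(x))=\Tr(x+x^2+1)=1$. So for $c=1$ and $t\in\F_8^\times$ the sum is $S(t)=2$, and $|S(t)|^2/8$ is not integral. By Lemma \ref{finite}, $G_1$ is infinite. Hence $G_\Omega=E$.

Finally, the Swan conductor of $\GG_c^{\otimes2n}$ is the same for all $c\neq0$. To see this, use Proposition \ref{local} and Lemma \ref{Z}. The part of $V^{\otimes2n}$ on which $Z$ acts non-trivially has slope $57/56$. On the rest $Z(M)$ acts trivially, so by \eqref{square} the group $P$ acts on it by characters $\LL_{\psi(ur^{19}+u'br)}$, where $u,u'\in\F_{64}$ and the multiplicities do not depend on $b$. The conductors of these characters are the same for all $b\neq0$.

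By Deligne's semicontinuity theorem \cite{Lau81}, the dimension of $\HHH^2_c(\AAA^1,\GG_c^{\otimes2n})$ is therefore independent of $c\neq0$. Thus the reductive groups $\{\pm1\}G_c\subseteq E$ have the same invariants in all tensor powers of the self-dual representation $V$. They are then equal, and so $G_c=E$.
\end{proof}

\begin{cor}
The family of hyperelliptic curves $y^2+y=x^{57}+x^9+x^7+tx$ over $\AAA^1_{\F_2}$ has genus $28$, and the geometric monodromy group of its first cohomology is $E_7$.
\end{cor}

\begin{proof}
This cohomology is the sheaf $\FF_{56}=\GG_1$.
\end{proof}

\begin{cor}
Each of the groups $F_4$, $E_6$, $E_7$ and $E_8$ is the monodromy group of an irreducible local system on $\AAA^1$, in characteristic $2$ or $3$, which is rigid as a $\GL_n$-local system.
\end{cor}

\begin{proof}
Sheaves of rank one are rigid, and the Fourier transform preserves the index of rigidity \cite[Theorem 3.0.2]{Kat96}.
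\end{proof}

\begin{cor}
Let $\FF$ be one of $\FF_{26}$, $\FF_{27}$, $\FF_{56}$, $\FF_{248}$, defined over $\F_q$, and let $S_n(t)$ be the sum \eqref{sum} over $\F_{q^n}$. There is a complex number $\beta$ with $|\beta|=\sqrt q$ such that, as $n\to\infty$, the numbers $-S_n(t)/\beta^n$ for $t\in\F_{q^n}$ become equidistributed like the trace on $V$ of a Haar random element of the compact group $F_4$, $E_6$, $E_7$, $E_8$ respectively. For $\FF_{56}$ one can take $\beta=\sqrt q$.
\end{cor}

\begin{proof}
In each case the normalizer of $G$ in $\GL(V)$ is generated by $G$ and the scalars. So for a suitable $\beta$ the arithmetic monodromy group of $\FF\otimes\beta^{-\deg}$ is $G$, and taking determinants shows that $|\beta|=\sqrt q$. The twist of $\FF_{56}$ by $\beta=\sqrt q$ is symplectic, and $E_7$ is its own normalizer in $\mathrm{Sp}_{56}$. Now apply Deligne's equidistribution theorem \cite{Del80}, in the form given in \cite[Chapter 3]{Kat88}.
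\end{proof}

\begin{thebibliography}{KRLT24}

\bibitem[Bli17]{Bli}
H.~F. Blichfeldt, \emph{Finite collineation groups}, University of Chicago Press, 1917.

\bibitem[B\"ul05]{Bul}
O.~B\"ultel, \emph{Construction of abelian varieties with given monodromy}, Geom. Funct. Anal. \textbf{15} (2005), 634--696.

\bibitem[Del79]{Del79}
P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. \textbf{33}, part 2 (1979), 247--289.

\bibitem[Del80]{Del80}
P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[GR94]{GR}
R.~L. Griess and A.~J.~E. Ryba, \emph{Embeddings of $U_3(8)$, $Sz(8)$ and the Rudvalis group in algebraic groups of type $E_7$}, Invent. Math. \textbf{116} (1994), 215--241.

\bibitem[GV92]{GV}
G.~van der Geer and M.~van der Vlugt, \emph{Reed--Muller codes and supersingular curves. I}, Compositio Math. \textbf{84} (1992), 333--367.

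\bibitem[Har93]{Har}
D.~Harbater, \emph{Formal patching and adding branch points}, Amer. J. Math. \textbf{115} (1993), 487--508.

\bibitem[HNY13]{HNY}
J.~Heinloth, B.-C. Ng\^o and Z.~Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. \textbf{177} (2013), 241--310.

\bibitem[JKY23]{JKY}
K.~Jakob, M.~Kamgarpour and L.~Yi, \emph{Airy sheaves for reductive groups}, Proc. London Math. Soc. \textbf{126} (2023), 390--428.

\bibitem[Kat87]{Kat87}
N.~M. Katz, \emph{On the monodromy groups attached to certain families of exponential sums}, Duke Math. J. \textbf{54} (1987), 41--56.

\bibitem[Kat88]{Kat88}
N.~M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Annals of Mathematics Studies, vol. 116, Princeton University Press, 1988.

\bibitem[Kat90]{Kat90}
N.~M. Katz, \emph{Exponential sums and differential equations}, Annals of Mathematics Studies, vol. 124, Princeton University Press, 1990.

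\bibitem[Kat96]{Kat96}
N.~M. Katz, \emph{Rigid local systems}, Annals of Mathematics Studies, vol. 139, Princeton University Press, 1996.

\bibitem[Kat04]{Kat04}
N.~M. Katz, \emph{Notes on $G_2$, determinants, and equidistribution}, Finite Fields Appl. \textbf{10} (2004), 221--269.

\bibitem[KLM26]{KLM}
T.~Kr\"amer, D.~Litt and M.~Maculan, \emph{$E_6$-local systems from cubic threefolds}, arXiv:2604.20970.

\bibitem[KRLT24]{KRLT}
N.~M. Katz, A.~Rojas-Le\'on and P.~H. Tiep, \emph{On some Airy sheaves of Laurent type}, Eur. J. Math. \textbf{10} (2024), article no. 65.

\bibitem[KT25a]{KT}
N.~M. Katz and P.~H. Tiep, \emph{Exponential sums, hypergeometric sheaves, and monodromy groups}, Annals of Mathematics Studies, Princeton University Press, 2025.

\bibitem[KT25b]{KTL}
N.~M. Katz and P.~H. Tiep, \emph{Airy sheaves of Laurent type: an introduction}, Rend. Lincei Mat. Appl. \textbf{36} (2025), 531--562.

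\bibitem[Lau81]{Lau81}
G.~Laumon, \emph{Semi-continuit\'e du conducteur de Swan (d'apr\`es P. Deligne)}, Ast\'erisque \textbf{82--83} (1981), 173--219.

\bibitem[Lau87]{Lau87}
G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES \textbf{65} (1987), 131--210.

\bibitem[L\"ub01]{Lub}
F.~L\"ubeck, \emph{Small degree representations of finite Chevalley groups in defining characteristic}, LMS J. Comput. Math. \textbf{4} (2001), 135--169.

\bibitem[RL17]{RL}
A.~Rojas-Le\'on, \emph{Finite monodromy of some families of exponential sums}, arXiv:1711.01584.

\bibitem[Ser79]{Ser}
J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics, vol. 67, Springer, 1979.

\bibitem[\v Suc00]{Such}
O.~\v Such, \emph{Monodromy of Airy and Kloosterman sheaves}, Duke Math. J. \textbf{103} (2000), 397--444.

\bibitem[XY26]{XY}
D.~Xu and L.~Yi, \emph{Frobenius structure on rigid connections and arithmetic applications}, arXiv:2603.09252.

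\end{thebibliography}

\end{document}
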